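\documentclass[11pt,reqno]{amsart}
\usepackage{amsthm,amssymb,amsmath}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{proposition}{Proposition}

\theoremstyle{definition}
\newtheorem{definition}{\sc Definition}
\newtheorem*{examples}{Examples}
\newtheorem{remark}{\bf Remark}

\newcommand{\E}{\mathbb E}
\newcommand{\dv}{{\rm div}\,}

\begin{document}

\title[Inviscid Boussinesq equations with constant transport noise]{Global regularity by constant transport noise for the inviscid Boussinesq equations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We consider the two-dimensional Boussinesq equations with neither viscosity nor diffusivity, the temperature being subject to a spatially constant transport noise. We prove that, however weak the noise, classical solutions are global with probability one. Without noise they can blow up in finite time. We also prove global existence and uniqueness for bounded initial vorticity and a large class of discontinuous initial temperatures.
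\end{abstract}

\maketitle

\section{Introduction}

In what follows $D$ is either the plane $\mathbb R^2$ or the torus $\mathbb R^2/\mathbb Z^2$, and all function spaces are taken over $D$. We fix a filtered probability space $(\Omega,\mathcal F,\mathcal F_t,\mathbb P)$ satisfying the usual conditions and a two-dimensional $\mathcal F_t$-Brownian motion $B_t$. The sign $\circ$ indicates a Stratonovich integral, and $e_2=(0,1)$.

\medskip

We study the Euler equations coupled, through buoyancy, to the stochastic transport equation (STE):
\begin{equation}
\label{bous}
\begin{array}{c}
\partial_t u+u\cdot\nabla u+\nabla p=\theta e_2,\qquad \dv u=0,\\[2mm]
d\theta+u\cdot\nabla\theta\,dt+\sigma\nabla\theta\circ dB_t=0,\\[2mm]
u|_{t=0}=u_0,\qquad \theta|_{t=0}=\theta_0 .
\end{array}
\end{equation}
Here $u$ is the velocity, $p$ the pressure, $\theta$ the temperature, and $\sigma$ a real constant.

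For $\sigma=0$ this is the inviscid Boussinesq system, the standard two-dimensional model of the axisymmetric Euler equations with swirl. It is well posed locally in time in Sobolev and H\"older spaces \cite{CN,CKN}, but not globally. Elgindi and Pasqualotto \cite{EP} constructed compactly supported $C^{1,\gamma}$ solutions on $\mathbb R^2$ that blow up in finite time. In the presence of a boundary, Chen and Hou \cite{CH} obtained blow-up from smooth data. For a discontinuous $\theta_0$ even uniqueness fails: the Rayleigh--Taylor configuration gives rise to infinitely many bounded weak solutions that satisfy an energy inequality \cite{GK}. Global well-posedness is known once viscosity or diffusivity is added \cite{C,DP,HKR}.

The linear equation $d\theta+b\cdot\nabla\theta\,dt+\sigma\nabla\theta\circ dB_t=0$ with a given deterministic drift $b$ is the basic example of a PDE regularized by noise. Flandoli, Gubinelli and Priola \cite{FGP} treated H\"older drifts. Beck, Flandoli, Gubinelli and Maurelli \cite{BFGM} reached the critical Ladyzhenskaya--Prodi--Serrin class. Kinzebulatov, Sem\"enov and Song \cite{KSS} showed, in dimensions $d\geq3$, that Sobolev regularity of the initial function persists for form-bounded drifts with small relative bound. The declared aim of this line of work is to obtain the same effect for the equations of fluid dynamics. The obstacle, pointed out in \cite{FGP}, is that the drift is then random. For a drift of the form $b_0(x-\sigma B_t)$ a translation removes the noise, and the same translation removes a constant noise from the Euler equations.

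The nonlinear theory has therefore turned to other noises (see, however, \cite{GM} for conservation laws with a spatially inhomogeneous flux). Spatially rough noise of Kraichnan type gives uniqueness for the planar Euler equations with unbounded vorticity \cite{CM,BG} and for the Boussinesq equations with zero viscosity \cite{JL}. Strong noise acting on high modes prevents blow-up in the Navier--Stokes equations with probability close to one \cite{FL,A}; see also \cite{JR}. Superlinear It\^o noise prevents blow-up in the Euler equations almost surely \cite{BMX}. On the other hand, smooth transport noise does not restore uniqueness of H\"older solutions of the three-dimensional Euler equations \cite{HLP}. For the inviscid Boussinesq equations with smooth transport noise, local well-posedness and continuation criteria are proved in \cite{AB}, and a scaling limit to the viscous system in \cite{Lu}.

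We show that for \eqref{bous} the constant noise of \cite{FGP,BFGM,KSS} is enough. The central result is the following. For every $\sigma\neq0$, $k\geq1$ and $0<\gamma<1$, and for data $u_0,\theta_0\in C^{k,\gamma}$ of any size, with finite energy and with compactly supported vorticity and temperature,
\begin{equation}
\label{key}
\sup_{0\leq t\leq T}\bigl(\|u(t)\|_{C^{k,\gamma}}+\|\theta(t)\|_{C^{k,\gamma}}\bigr)<\infty\quad\text{for all }T<\infty,\text{ almost surely},
\end{equation}
see Theorem \ref{thm_reg}. By \cite{EP}, this is false for $\sigma=0$. We know of no earlier result in which a smooth linear transport noise of arbitrarily small intensity gives almost sure global regularity for an inviscid fluid model that is known to blow up. Moreover, $\theta_0$ may be discontinuous: the vorticity then stays bounded (Theorem \ref{thm_ex}), and the solution is unique among all adapted bounded weak solutions that satisfy the energy inequality (Theorem \ref{thm_un}).

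\medskip

Three comments on the nature of this effect are in order.

\smallskip

1.~The noise in \eqref{bous} dissipates nothing. The temperature is at all times a rearrangement of $\theta_0$ by a measure preserving diffeomorphism, and the energy balance is the deterministic one.

\smallskip

2.~What matters is the motion of $\theta$ \emph{relative} to $u$. Suppose that $u$ carries the noise $\sigma_1\nabla u\circ dB_t$ and $\theta$ carries $\sigma_2\nabla\theta\circ dB_t$. The shift $x\mapsto x+\sigma_1B_t$ turns this system into \eqref{bous} with $\sigma=\sigma_2-\sigma_1$. Thus the obstruction described above occurs only for $\sigma_1=\sigma_2$. In particular, one may equally well put the noise on the velocity alone.

\smallskip

3.~The relative motion multiplies a Fourier mode of $\theta$ of frequency $\xi$ by $e^{-i\sigma\xi\cdot B_t}$, whose integral over $[0,t]$ has size at most $2\sqrt t/(|\sigma||\xi|)$ in $L^2(\Omega)$. We use this gain of one derivative twice. First, fluid particles average the source $\partial_1\theta$ of the vorticity, so that the conserved norms of $\theta$ control the vorticity in every $L^m$, $m<\infty$. The unknown that exhibits this is a stochastic version of the one used by Hmidi, Keraani and Rousset \cite{HKR} for the diffusive system. Second, the characteristics of the STE average $\nabla u$. The argument of \cite{BFGM,KSS}, which closes the equations for the moments of $\nabla\theta$, is not available for a random drift. We use instead Zvonkin's transformation \cite{Z,FGP}, constructed separately at each time. This is possible because $u$, which carries no noise, is Lipschitz in time with values in $L^m$. (That additional structure of a random drift can replace its being deterministic is known from \cite{CG,DR}.) The second step uses only the norms delivered by the first, so the argument closes.

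\subsection*{Notations}
We write $\langle f,g\rangle:=\int_D f\cdot g\,dx$, $\|\cdot\|_m$ for the norm of $L^m$, $J_T:=[0,T]$, and $U_R:=\{|x|\leq R\}$. Functions on the torus are regarded as periodic functions on $\mathbb R^2$, and conditions on their supports are to be ignored. The norm of $C^{k,\gamma}$ includes the suprema of the function and of its derivatives up to order $k$; $C^\gamma:=C^{0,\gamma}$. The Leray projection is denoted by $P$, and $\eta_r$ is a standard mollifier supported in $U_r$. A family of random variables $Z_\iota\geq 0$ is \emph{bounded in probability} if $\sup_\iota\mathbb P(Z_\iota>K)\to0$ as $K\to\infty$.

Put
$$
\kappa:=\frac{\sigma^2}{2},\qquad \Lambda:=(1-\kappa\Delta)^{-1},\qquad\text{so that}\quad \kappa\Delta\Lambda=\Lambda-1 .
$$
We recall that $\Lambda:L^m\to W^{2,m}$ is bounded for $1<m<\infty$, and that for $m>2$ the space $W^{1,m}$ is an algebra embedded in $C^{1-2/m}$.

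The following estimates are classical, see \cite{BCD,MB}. If $u\in L^2$ is divergence-free and $\omega:=\partial_1u_2-\partial_2u_1$, then for $2\leq m<\infty$
\begin{gather}
\|\nabla u\|_m\leq Cm\|\omega\|_m,\qquad \|u\|_{W^{1,m}}\leq C_m(\|u\|_2+\|\omega\|_m),\label{cz}\\
|u(x)-u(y)|\leq C(\|u\|_2+\|\omega\|_\infty)\,|x-y|\log\bigl(e+|x-y|^{-1}\bigr),\label{loglip}\\
\|u\|_{C^{k,\gamma}}\leq C(\|u\|_2+\|\omega\|_{C^{k-1,\gamma}}),\qquad
\|\nabla u\|_\infty\leq C\|u\|_2+C(1+\|\omega\|_\infty)\log(e+\|\omega\|_{C^\gamma}).\label{bkm}
\end{gather}

\section{Main results}

From now on $\sigma\neq0$, and the initial data are deterministic. In It\^o form, system \eqref{bous} reads
\begin{equation}
\label{cp}\tag{CP}
\begin{aligned}
u(t)&=u_0+\int_0^tP\bigl(\theta e_2-\dv(u\otimes u)\bigr)dr,\\
\theta(t)&=\theta_0+\int_0^t\bigl(\kappa\Delta\theta-\dv(u\theta)\bigr)dr-\sigma\int_0^t\nabla\theta\cdot dB_r .
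\end{aligned}
\end{equation}
The vorticity $\omega$ satisfies
\begin{equation}
\label{vort}
\partial_t\omega+u\cdot\nabla\omega=\partial_1\theta,
\end{equation}
and the characteristics of the STE are the solutions of
\begin{equation}
\label{flow}
Y_t(x)=x+\int_0^tu\bigl(r,Y_r(x)\bigr)dr+\sigma B_t .
\end{equation}

\begin{definition}
A \emph{weak solution} of \eqref{cp} is an adapted, weakly continuous $L^2$-valued process $(u,\theta)$ with $\dv u=0$ such that, almost surely, $u$ and $\theta$ are bounded in $L^2\cap L^\infty$ on every $J_T$ and \eqref{cp} holds in $H^{-2}$ for all $t$. It is \emph{admissible} if, almost surely,
\begin{equation}
\label{energy}
\|u(t)\|_2^2\leq\|u_0\|_2^2+2\int_0^t\langle\theta e_2,u\rangle dr\quad\text{for all }t\geq0 .
\end{equation}
\end{definition}

\begin{definition}
Let $0<s\leq1$, $M\geq2$. We write $(u_0,\theta_0)\in\mathbf D_{s,M}$ if $\dv u_0=0$, the functions $\omega_0$ and $\theta_0$ are supported in $U_M$, and
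$$
\|u_0\|_2+\|\omega_0\|_\infty+\|\theta_0\|_\infty\leq M,\qquad \|\theta_0(\cdot+z)-\theta_0\|_1\leq M|z|^s\quad(z\in\mathbb R^2).
$$
\end{definition}

\begin{examples}
The last condition holds, for suitable $s$ and $M$, in each of the following cases.

1.~$\theta_0$ is H\"older continuous, with any positive exponent, and has compact support.

2.~$\theta_0$ is the indicator of a bounded set of finite perimeter. Here the source $\partial_1\theta_0$ in \eqref{vort} is only a measure.

3.~$\theta_0$ is the indicator of a bounded set whose boundary has upper Minkowski dimension less than $2$.
\end{examples}

We begin with existence.

\begin{theorem}
\label{thm_ex}
Let $\sigma\neq0$ and $(u_0,\theta_0)\in\mathbf D_{s,M}$ for some $s$, $M$. Then \eqref{cp} has a weak solution, adapted to the completed filtration of $B$, for which the following hold almost surely for every $T<\infty$.

{\rm(\textit{i})} $\sup_{t\in J_T}(\|\omega(t)\|_2+\|\omega(t)\|_\infty)<\infty$, and \eqref{energy} holds with equality.

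{\rm(\textit{ii})} Equation \eqref{flow} has a unique solution for every $x$. The maps $Y_t$ are measure preserving $C^1$ diffeomorphisms,
$$
\sup_{t\in J_T}\|\nabla Y_t\|_{C^\gamma(U_R)}<\infty\quad\text{for all }\gamma<1,\ R<\infty,
$$
and $\theta(t)=\theta_0\circ Y_t^{-1}$.
\end{theorem}

In particular, a $C^{1,\gamma}$ interface between two values of the temperature remains a $C^{1,\gamma}$ curve for all time.

The next theorem excludes blow-up.

\begin{theorem}
\label{thm_reg}
Assume in addition that $u_0,\theta_0\in C^{k,\gamma}$, where $k\geq1$, $0<\gamma<1$. Then the solution of Theorem \ref{thm_ex} satisfies \eqref{key}. In particular, if the data are $C^\infty$, then almost surely $u(t)$ and $\theta(t)$ are $C^\infty$ for all $t\geq0$.
\end{theorem}

\begin{theorem}
\label{thm_un}
Let $\sigma\neq0$, and let $(u,\theta)$ be a weak solution of \eqref{cp} whose vorticity is almost surely bounded in $L^2\cap L^\infty$ on every $J_T$. Then every admissible weak solution with the same initial data and the same Brownian motion is indistinguishable from $(u,\theta)$. In particular, for data in $\mathbf D_{s,M}$ there is exactly one admissible weak solution.
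\end{theorem}

No differentiability of the competing solution is assumed in Theorem \ref{thm_un}.

\begin{remark}[On what is not covered]
Our bounds degenerate as $\sigma\to0$, as they must. We do not treat domains with boundary, to which a constant two-dimensional noise cannot be tangent, so the scenario of \cite{CH} is outside the scope of the theorems. Nor do we prove that the vorticity is bounded when $\theta_0$ is merely bounded.
\end{remark}

\section{A priori estimates}

In this section $(u_0,\theta_0)\in\mathbf D_{s,M}$ is \emph{smooth}, that is, belongs to $H^k$ for all $k$. The constants may depend on $\sigma$, $s$, $M$, $T$, but not on higher norms of the data.

For $\tilde\theta(t,x):=\theta(t,x+\sigma B_t)$, system \eqref{bous} becomes
\begin{equation}
\label{path}
\partial_tu+P(u\cdot\nabla u)=P\bigl(\tilde\theta(t,\cdot-\sigma B_t)e_2\bigr),\qquad
\partial_t\tilde\theta+u(t,\cdot+\sigma B_t)\cdot\nabla\tilde\theta=0 .
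\end{equation}
Translations preserve all Sobolev and H\"older norms. Hence the energy method for the deterministic system \cite{CN,MB} applies to \eqref{path} for each continuous path $B$. It gives a unique solution $(u,\tilde\theta)\in C^1([0,\zeta),H^k)$, $k\geq3$, on a maximal interval, with
\begin{equation}
\label{hk}
\frac{d}{dt}\|(u,\tilde\theta)\|^2_{H^k}\leq C_k\bigl(1+\|\nabla u\|_\infty+\|\nabla\theta\|_\infty\bigr)\|(u,\tilde\theta)\|^2_{H^k}.
\end{equation}
The solution is the limit of non-anticipating approximations, so it is adapted. The times $\zeta_n:=n\wedge\inf\{t:\|(u,\theta)(t)\|_{H^3}\geq n\}$ are stopping times that increase to $\zeta$. By It\^o's formula, $(u,\theta)$ satisfies \eqref{cp} on $[0,\zeta)$.

The maps $Y_t$ are smooth and measure preserving, and $\theta(t)\circ Y_t=\theta_0$. Also, \eqref{energy} holds with equality. Therefore
\begin{equation}
\label{cons}
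\|\theta(t)\|_m=\|\theta_0\|_m\quad(1\leq m\leq\infty),\qquad \|u(t)\|_2\leq\|u_0\|_2+t\|\theta_0\|_2 .
\end{equation}
A $2\times2$ matrix with determinant $1$ has the same norm as its inverse. So, for every smooth $f$,
\begin{equation}
\label{grad}
\bigl|\nabla(f\circ Y_t^{-1})\bigr|\bigl(Y_t(x)\bigr)\leq|\nabla Y_t(x)|\,|\nabla f(x)| .
\end{equation}

We shall use the continuation criterion of \cite{CN,CKN} in the following form.

\begin{lemma}
\label{lem_bkm}
Fix a path $B$, and suppose that $\|\nabla\theta(t)\|_\infty\leq L$ for $t<\zeta\wedge T$. Then $\zeta>T$. Moreover, for $k\geq1$, $0<\gamma<1$, the norms of $u(t)$ and $\theta(t)$ in $C^{k,\gamma}$, $t\in J_T$, are bounded by a quantity that depends only on $k$, $\gamma$, $L$, $M$, $T$ and the $C^{k,\gamma}$ norms of the data.
\end{lemma}

\begin{proof}
By \eqref{vort}, $\|\omega\|_\infty\leq M+TL$. If $\partial_tf+v\cdot\nabla f=g$, then, comparing two characteristics,
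$$
\|f(t)\|_{C^\gamma}\leq\|f(0)\|_{C^\gamma}+\int_0^t\bigl(\|\nabla v\|_\infty\|f\|_{C^\gamma}+\|g\|_{C^\gamma}\bigr)dr .
$$
Apply this to $\omega$ and to $\nabla\tilde\theta$, and use \eqref{bkm}, \eqref{cons}. For $H:=e+\|\omega\|_{C^\gamma}+\|\nabla\theta\|_{C^\gamma}$ we get $H(t)\leq H(0)+C\int_0^tH\log H\,dr$, where $C=C(\gamma,L,M,T)$. Hence $H$ and $\|\nabla u\|_\infty$ are bounded, and $\zeta>T$ by \eqref{hk}. This settles $k=1$. For $k\geq2$ apply the same inequality to $\nabla^{k-1}\omega$ and $\nabla^k\tilde\theta$. Given the bounds of order $k-1$, the resulting inequality is linear in the norms of order $k$, and Gronwall's lemma completes the induction.
\end{proof}

The first estimate uses no regularity of $\theta$.

\begin{proposition}
\label{prop_lm}
For every $2<m<\infty$ there is a constant $C$ such that
\begin{equation}
\label{E1}\tag{$E_1$}
\E\sup_{t<\zeta\wedge T}\|\omega(t)\|_m^m\leq C .
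\end{equation}
\end{proposition}

The second one concerns the STE with a random drift.

\begin{proposition}
\label{prop_ste}
Let $2<m<\infty$, $0<\gamma<1-\frac2m$, and let $\tau\leq T$ be a stopping time. Let $b$ be an adapted vector field which belongs to $C^1([0,\tau],H^k)$ for all $k$ and satisfies
$$
\|b(t)\|_{W^{1,m}}+\|\partial_tb(t)\|_m\leq K\qquad(t\leq\tau)
$$
for a constant $K$. Let $Y$ be the solution of \eqref{flow} with $b$ in place of $u$. Then, for $q,R<\infty$,
\begin{equation}
\label{E2}\tag{$E_2$}
\E\sup_{t\leq\tau}\|\nabla Y_t\|^q_{C^\gamma(U_R)}\leq C(\sigma,m,\gamma,q,K,R,T).
\end{equation}
\end{proposition}

Together they give global regularity for smooth data.

\begin{proposition}
\label{prop_glob}
We have $\zeta=\infty$ almost surely. For all $\gamma<1$ and $R<\infty$, the random variables $\sup_{t\in J_T}\|\nabla Y_t\|_{C^\gamma(U_R)}$ are bounded in probability, uniformly over smooth data in $\mathbf D_{s,M}$.
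\end{proposition}

The last estimate is needed only for rough temperatures.

\begin{proposition}
\label{prop_inf}
The random variables $\sup_{t\in J_T}\|\omega(t)\|_\infty$ are bounded in probability, uniformly over smooth data in $\mathbf D_{s,M}$.
\end{proposition}

\begin{proof}[Proof of Proposition \ref{prop_lm}]
Set
$$
\Psi:=\partial_1\Lambda\theta,\qquad \Gamma:=\omega+\Psi .
$$
Applying $\partial_1\Lambda$ to the equation for $\theta$ and using $\kappa\Delta\Lambda=\Lambda-1$, we find
$$
d\Psi=\bigl(\Psi-\partial_1\theta-\partial_1\Lambda\,\dv(u\theta)\bigr)dt-\sigma\nabla\Psi\cdot dB_t .
$$
When this is added to \eqref{vort}, the term $\partial_1\theta$ cancels:
\begin{equation}
\label{gamma}
d\Gamma+u\cdot\nabla\Gamma\,dt=g\,dt-\sigma\nabla\Psi\cdot dB_t,\qquad g:=\Psi+u\cdot\nabla\Psi-\partial_1\Lambda\,\dv(u\theta).
\end{equation}
The operators $\partial_1\Lambda$ and $\nabla\partial_1\Lambda$ are bounded on $L^m$. So, by \eqref{cons}, $\|\Psi\|_m+\|\nabla\Psi\|_m\leq C$, and
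\begin{align*}
\|g\|_m&\leq C(1+\|u\|_\infty)\\
&\quad(\text{by \eqref{cz} and \eqref{cons}, since $m>2$})\\
&\leq C(1+\|\omega\|_m)\leq C(1+\|\Gamma\|_m).
\end{align*}
Let $Z:=1+\|\Gamma\|_m^m$. As $\dv u=0$, It\^o's formula gives
$$
dZ=m\langle|\Gamma|^{m-2}\Gamma,g\rangle dt+\kappa m(m-1)\langle|\Gamma|^{m-2},|\nabla\Psi|^2\rangle dt-\sigma m\sum_{l=1}^2\langle|\Gamma|^{m-2}\Gamma,\partial_l\Psi\rangle dB^l_t .
$$
By H\"older's inequality, each coefficient on the right is at most $CZ$ in absolute value. The Burkholder--Davis--Gundy (BDG) inequality and Gronwall's lemma yield $\E\sup_{t\leq\zeta_n\wedge T}Z\leq C$, with $C$ independent of $n$. Letting $n\to\infty$ and using $\|\Psi\|_m\leq C$, we obtain \eqref{E1}.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop_ste}]
All processes are stopped at $\tau$. Put $\gamma_0:=1-\frac2m$.

\smallskip

\textit{Step 1.}~Let $R_\lambda:=(\lambda-\kappa\Delta)^{-1}$. The operator $\nabla R_\lambda$ has norm at most $C\lambda^{-1/2}$ on $L^m$ and on $W^{1,m}$. Hence $S_t:=b(t)\cdot\nabla R_\lambda$ has norm at most $CK\lambda^{-1/2}$ on both spaces. Fix a deterministic $\lambda$ so large that this is at most $\frac12$, and define, componentwise,
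$$
V(t):=R_\lambda(1-S_t)^{-1}b(t).
$$
Then $V$ is adapted and solves, for each $t$, the elliptic equation
\begin{equation}
\label{ell}
\lambda V-\kappa\Delta V-b\cdot\nabla V=b .
\end{equation}
We have $\|V\|_{W^{3,m}}\leq C$ and $\|\nabla V\|_\infty\leq C\|\nabla V\|_{W^{1,m}}\leq CK\lambda^{-1/2}$. Increasing $\lambda$, we may assume that the matrix $\nabla V=(\partial_lV_i)_{i,l}$ has norm at most $\frac12$ everywhere. By elliptic regularity, $V$ is smooth in $x$ and $C^1$ in $t$. Differentiating \eqref{ell} in $t$ gives
$$
\partial_tV=R_\lambda(1-S_t)^{-1}\bigl(\partial_tb+\partial_tb\cdot\nabla V\bigr),\qquad\text{so}\quad\|\partial_tV\|_{W^{2,m}}\leq C .
$$
Thus, with $a:=\lambda V+\partial_tV$, the Sobolev embedding yields the deterministic bound
\begin{equation}
\label{coef}
\|a(t)\|_{C^{1,\gamma_0}}+\|\nabla V(t)\|_{C^{1,\gamma_0}}\leq C .
\end{equation}

\textit{Step 2.}~The field $V$ is adapted and has no martingale part, so the It\^o--Wentzell formula \cite{Ku} contains no cross term. In view of \eqref{ell}, the process $\hat Y_t:=Y_t+V(t,Y_t)$ satisfies
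$$
d\hat Y_t=a(t,Y_t)dt+\sigma\bigl(I+\nabla V(t,Y_t)\bigr)dB_t .
$$
Since $|\nabla V|\leq\frac12$, the ratio of $|\hat Y_t(x)-\hat Y_t(y)|$ to $|Y_t(x)-Y_t(y)|$ lies in $[\frac12,\frac32]$. By \eqref{coef}, the BDG inequality and Gronwall's lemma,
\begin{equation}
\label{twopoint}
\E\sup_t|Y_t(x)-Y_t(y)|^q\leq C_q|x-y|^q\qquad(q\geq2).
\end{equation}

\textit{Step 3.}~The matrix $Q_t:=\nabla Y_t$ solves $\dot Q_t=\nabla b(t,Y_t)Q_t$. Put $\hat Q_t:=(I+\nabla V(t,Y_t))Q_t$. Differentiating \eqref{ell} in $x$, we have
$$
(\kappa\Delta+b\cdot\nabla)\nabla V=\lambda\nabla V-(I+\nabla V)\nabla b .
$$
Therefore the terms containing $\nabla b$ cancel in It\^o's formula for $\hat Q$, and
$$
d\hat Q_t=A_0(t,Y_t)\hat Q_t\,dt+\sum_{l=1}^2A_l(t,Y_t)\hat Q_t\,dB^l_t,\qquad \hat Q_0=I+\nabla V(0,x),
$$
where $A_0:=(\nabla a)(I+\nabla V)^{-1}$ and $A_l:=\sigma(\partial_l\nabla V)(I+\nabla V)^{-1}$. By \eqref{coef}, $\|A_l(t)\|_{C^{\gamma_0}}\leq C$ for $l=0,1,2$. Hence $\E\sup_t|\hat Q_t(x)|^q\leq C_q$.

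The difference $\hat Q(x)-\hat Q(y)$ solves the same linear equation as $\hat Q(x)$, with the additional terms $\bigl(A_l(t,Y_t(x))-A_l(t,Y_t(y))\bigr)\hat Q_t(y)$. By \eqref{twopoint} and the Cauchy--Schwarz inequality, their $L^q(\Omega)$ norms are at most $C|x-y|^{\gamma_0}$. We apply the BDG inequality and Gronwall's lemma once more, and return to $Q=(I+\nabla V(t,Y))^{-1}\hat Q$ by means of \eqref{coef} and \eqref{twopoint}. The result is
$$
\E\sup_t|Q_t(x)|^q\leq C_q,\qquad \E\sup_t|Q_t(x)-Q_t(y)|^q\leq C_q|x-y|^{\gamma_0q}\qquad(|x-y|\leq1).
$$
Kolmogorov's criterion, applied to the $C(J_T)$-valued field $x\mapsto Q(x)$, gives \eqref{E2} for all $q$ with $\gamma_0-\frac2q>\gamma$, and hence for all $q$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop_glob}]
Choose $m$ with $\gamma<1-\frac2m$. For $K>\|\omega_0\|_m$ let $\tau_K$ be the minimum of $\zeta\wedge T$ and the first time at which $\|\omega\|_m\geq K$. For $t<\tau_K$, \eqref{cz} and \eqref{cons} give $\|u\|_{W^{1,m}}\leq C_K$ and
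$$
\|\partial_tu\|_m=\|P(\theta e_2-u\cdot\nabla u)\|_m\leq C\bigl(\|\theta\|_m+\|u\|_\infty\|\nabla u\|_m\bigr)\leq C_K .
$$
We apply Proposition \ref{prop_ste} with $b=u$, $\tau=\tau_K\wedge\zeta_n$, and let $n\to\infty$. Combining the result with \eqref{E1}, we obtain for every $L>0$
$$
\mathbb P\Bigl(\sup_{t<\zeta\wedge T}\|\nabla Y_t\|_{C^\gamma(U_R)}>L\Bigr)\leq CK^{-m}+\frac{C_K}{L}.
$$
The right-hand side is made small by choosing first $K$ and then $L$. Taking $R=M$ and using \eqref{grad}, we see that $\|\nabla\theta\|_\infty$ is almost surely bounded on $[0,\zeta\wedge T)$. By Lemma \ref{lem_bkm}, $\zeta>T$. Since $T$ is arbitrary, both assertions follow.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop_inf}]
Fix a large $K$ and let
$$
\tau:=T\wedge\inf\Bigl\{t:\ \|\omega(t)\|_8+|B_t|+\sup_{U_{M+1}}|\nabla Y_t|\geq K\Bigr\}.
$$
By Propositions \ref{prop_lm} and \ref{prop_glob}, $\mathbb P(\tau<T)\to0$ as $K\to\infty$, uniformly in the data. Thus it suffices to bound $\sup_{t\leq\tau}\|\omega\|_\infty$ in probability for a fixed $K$. Below, the constants may depend on $K$. For $t\leq\tau$ we have $\|u\|_{W^{1,8}}+\|u\|_{C^{3/4}}\leq C$, and $\theta(t)$ is supported in a fixed disc.

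\smallskip

\textit{Step 1.}~We claim that
\begin{equation}
\label{besov}
\|\theta(t,\cdot+z)-\theta(t)\|_8\leq C|z|^{s/8}\qquad(t\leq\tau,\ z\in\mathbb R^2).
\end{equation}
It is enough to consider $r:=|z|\leq1$. Let $f:=\eta_r*\theta_0$. Then $\|\theta_0-f\|_1\leq Cr^s$ and $\|\nabla f\|_1\leq Cr^{s-1}$. Since $Y_t$ preserves the measure, \eqref{grad} gives
$$
\|\theta(t,\cdot+z)-\theta(t)\|_1\leq2\|\theta_0-f\|_1+r\|\nabla(f\circ Y_t^{-1})\|_1\leq Cr^s .
$$
Interpolating with $\|\theta\|_\infty\leq M$, we get \eqref{besov}.

\smallskip

\textit{Step 2.}~For a Schwartz kernel $k$ on $\mathbb R^2$ define
$$
\mathsf C[k](x):=\bigl(k*(u\cdot\nabla\theta)-u\cdot\nabla(k*\theta)\bigr)(x)=\int\nabla k(z)\cdot\bigl(u(x-z)-u(x)\bigr)\theta(x-z)\,dz .
$$
Then $f=k*\theta$ satisfies
\begin{equation}
\label{conv}
df=\bigl(\kappa\Delta f-u\cdot\nabla f-\mathsf C[k]\bigr)dt-\sigma\nabla f\cdot dB_t .
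\end{equation}
Let $\Pi_j$, $j\geq0$, be the inhomogeneous Littlewood--Paley projections, $\sum_j\Pi_j=1$, and let $k_j$ be the kernel of $\partial_1\Lambda\Pi_j$. Its symbol has order $-1$, so
$$
\int|z|^a|\nabla^lk_j(z)|\,dz\leq C_{a,l}\,2^{j(l-1-a)}\qquad(a,l\geq0).
$$
Put $\Psi_j:=k_j*\theta$ and $G_j:=\nabla\Psi_j$. For $t\leq\tau$ we then have
\begin{equation}
\label{blocks}
\|\Psi_j\|_\infty+\|\mathsf C[k_j]\|_\infty\leq C2^{-3j/4},\qquad \|G_j\|_8\leq C2^{-js/8},\qquad \|\mathsf C[\nabla k_j]\|_8\leq C .
\end{equation}
The first bound follows from $\|u\|_{C^{3/4}}\leq C$, the second from \eqref{besov} and $\int\nabla k_j=0$, and the third from $\|u(\cdot-z)-u\|_8\leq|z|\|\nabla u\|_8$.

\smallskip

\textit{Step 3.}~Fix $t_0\in J_T$. Let $X_t(x)$, $t\geq t_0$, be the trajectory of a fluid particle: $\dot X_t=u(t,X_t)$, $X_{t_0}=x$. For $t_0\leq t\leq\tau$ set
$$
I_j(t,x):=\int_{t_0}^t\partial_1\Pi_j\theta\bigl(r,X_r(x)\bigr)dr .
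$$
Suprema over empty time intervals are taken to be zero. We claim that, with $\varepsilon:=s/16$,
\begin{equation}
\label{point}
\Bigl\|\sup_{t_0\leq t\leq\tau}|I_j(t,x)|\Bigr\|_{L^q(\Omega)}\leq C_q2^{-j\varepsilon}\qquad(2\leq q<\infty),
\end{equation}
uniformly in $x$ and $t_0$. Indeed, $\kappa\Delta\Psi_j=\Psi_j-\partial_1\Pi_j\theta$, so evaluating \eqref{conv} along $X$ we find
$$
I_j(t,x)=\Psi_j(t_0,x)-\Psi_j(t,X_t)+\int_{t_0}^t\bigl(\Psi_j-\mathsf C[k_j]\bigr)(r,X_r)dr-\sigma\int_{t_0}^tG_j(r,X_r)\cdot dB_r .
$$
By \eqref{blocks}, the first three terms are bounded by $C2^{-3j/4}$. By the BDG inequality, it remains to show that $\chi:=|G_j|^2$ satisfies
\begin{equation}
\label{krylov}
\Bigl\|\int_{t_0}^{\tau\vee t_0}\chi(r,X_r)dr\Bigr\|_{L^q(\Omega)}\leq C_q2^{-js/8}.
\end{equation}
We have no smallness of $\chi$ in $L^\infty$, and so we average once more. By \eqref{conv} with $k=\nabla k_j$ and It\^o's formula,
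$$
d\chi=\bigl(\kappa\Delta\chi-\dv(u\chi)-2G_j\cdot\mathsf C[\nabla k_j]\bigr)dt-\sigma\nabla\chi\cdot dB_t .
$$
Hence $\phi:=\Lambda\chi$ satisfies
$$
d\bigl(\phi(t,X_t)\bigr)=(F-\chi)(t,X_t)dt-\sigma\nabla\phi(t,X_t)\cdot dB_t,
$$
where
$$
F:=\phi+u\cdot\nabla\phi-\Lambda\,\dv(u\chi)-2\Lambda\bigl(G_j\cdot\mathsf C[\nabla k_j]\bigr).
$$
The operators $\Lambda$ and $\nabla\Lambda$ map $L^4$ to $L^\infty$. So, by \eqref{blocks},
$$
\|\phi\|_\infty+\|\nabla\phi\|_\infty+\|F\|_\infty\leq C\|G_j\|_8^2+C\|G_j\|_8\|\mathsf C[\nabla k_j]\|_8\leq C2^{-js/8}.
$$
Integrating the equation for $\phi(t,X_t)$ and applying the BDG inequality, we obtain \eqref{krylov}, and thus \eqref{point}.

\smallskip

\textit{Step 4.}~We now pass to the supremum in $x$, on short time intervals. For $N>M$ let $\tau_N:=\tau\wedge\inf\{t:\|\omega(t)\|_\infty\geq N\}$. Let $h:=c/N$, where $0<c\leq1$ is a constant independent of $N$ to be fixed now, and let $\mathcal T:=[t_0,t_0+h]\cap[0,\tau_N]$.

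Put $\ell(t):=-\log|X_t(x)-X_t(y)|$. By \eqref{loglip}, $\dot\ell\geq-CN\ell$ on $\mathcal T$ as long as $\ell\geq1$. Choosing $c$ so that $e^{-Cc}\geq\frac12$, we get
$$
|X_t(x)-X_t(y)|\leq|x-y|^{1/2}\qquad(t\in\mathcal T,\ |x-y|\leq e^{-2}).
$$
Since $\|\nabla^l\Pi_j\theta\|_\infty\leq C2^{jl}$, it follows that for such $t$, $x$, $y$
\begin{equation}
\label{crude}
|I_j(t,x)|\leq Ch2^j,\qquad |I_j(t,x)-I_j(t,y)|\leq C2^{2j}|x-y|^{1/2}.
\end{equation}

By \eqref{vort}, $\omega(t,X_t(x))=\omega(t_0,x)+I(t,x)$, where $I:=\sum_jI_j$. In the plane, $I(t,x)=0$ for $x$ outside a fixed disc $U$, because then the trajectory does not meet the support of $\theta$. On the torus let $U:=U_2$. Take an $e^{-2}2^{-6j}$-net in $U$ with at most $C2^{12j}$ points. Using \eqref{point} with $q=24/\varepsilon$ at the points of the net, and \eqref{crude} elsewhere, we obtain
$$
\E\sup_{t\in\mathcal T,\,x\in U}|I_j(t,x)|\leq C2^{12j/q}2^{-j\varepsilon}+C2^{-j}\leq C2^{-j\varepsilon/2}.
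$$
Together with the first bound in \eqref{crude}, this gives
\begin{equation}
\label{short}
\E\sup_{t\in\mathcal T}\|I(t)\|_\infty\leq C\sum_{j\geq0}\min\{h2^j,2^{-j\varepsilon/2}\}\leq Ch^\beta,\qquad\beta:=\frac{\varepsilon}{2+\varepsilon}.
\end{equation}

\textit{Step 5.}~On $\mathcal T$ we have $\|\omega(t)\|_\infty\leq\|\omega(t_0)\|_\infty+\|I(t)\|_\infty$. We sum \eqref{short} over $t_0=0,h,2h,\dots$ in $J_T$ and arrive at
$$
\E\sup_{t\leq\tau_N}\|\omega(t)\|_\infty\leq M+C\Bigl(\frac Th+1\Bigr)h^\beta\leq CN^{1-\beta},
$$
with $C$ independent of $N$. If $\sup_{t\leq\tau}\|\omega\|_\infty\geq N$, then $\|\omega(\tau_N)\|_\infty=N$. By Chebyshev's inequality,
$$
\mathbb P\Bigl(\sup_{t\leq\tau}\|\omega(t)\|_\infty\geq N\Bigr)\leq CN^{-\beta},
$$
which proves the proposition.
\end{proof}

\section{Proof of Theorem \ref{thm_ex}}

We need a stability estimate. It combines Yudovich's argument \cite{Y} with an $H^{-1}$ estimate for the transported quantity, in the spirit of \cite{Lo}. The buoyancy term loses one derivative in these norms, and we recover it by the same correction as in \eqref{gamma}.

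Let $(u,\theta)$ be a weak solution whose vorticity is almost surely bounded in $L^2\cap L^\infty$ on every $J_T$. Let $(u',\theta')$ be an admissible weak solution, possibly with other initial data. Put
\begin{gather*}
\mathcal N(t):=\sum_{f\in\{u,\omega,\theta,u',\theta'\}}\bigl(\|f(t)\|_2+\|f(t)\|_\infty\bigr),\\
\mathcal D(t):=\|u'(t)-u(t)\|_2^2+\|\theta'(t)-\theta(t)\|^2_{H^{-1}} .
\end{gather*}
The process $\mathcal N$ is a countable supremum of continuous adapted processes. Hence $\tau_K:=T\wedge\inf\{t:\mathcal N(t)>K\}$ is a stopping time, and $\mathcal N\leq K$ on $[0,\tau_K]$ provided that $K\geq\mathcal N(0)$.

\begin{lemma}
\label{lem_stab}
There is a nondecreasing function $\mu$, depending only on $\sigma$, $K$, $T$, with $\mu(0)=\mu(0+)=0$, such that for $K\geq\mathcal N(0)$
$$
\E\sup_{t\leq\tau_K}\mathcal D(t)\leq\mu\bigl(\mathcal D(0)\bigr).
$$
\end{lemma}

\begin{proof}
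We work on $[0,\tau_K]$, and the constants depend on $\sigma$, $K$, $T$. Set
$$
w:=u'-u,\qquad\vartheta:=\theta'-\theta,\qquad\phi:=\Lambda\vartheta,\qquad \mathcal E:=\langle\vartheta,\phi\rangle=\|\phi\|_2^2+\kappa\|\nabla\phi\|_2^2,
$$
and
$$
y:=\|w\|_2^2+2\langle w,\phi e_2\rangle+3\mathcal E .
$$
Then $\frac12\|w\|_2^2+\mathcal E\leq y\leq\frac32\|w\|_2^2+5\mathcal E$, so $y$ is comparable with $\mathcal D$. With $S:=u'\otimes u'-u\otimes u$ and $\mathsf j:=u\vartheta+w\theta'$, we have
$$
\partial_tw=P(\vartheta e_2-\dv S),\qquad d\vartheta=(\kappa\Delta\vartheta-\dv\mathsf j)dt-\sigma\nabla\vartheta\cdot dB_t .
$$
The identities below are obtained by mollifying in $x$ and removing the mollification. This is legitimate because $w$, $S$, $\vartheta$, $\mathsf j$ are bounded in $L^2$ and $\phi$ is bounded in $H^2$.

\smallskip

\textit{Step 1.}~The field $u$ is bounded in $H^1\cap L^\infty$, and $\partial_tu$ is bounded in $L^2$. So $u$ satisfies the energy equality and may be used as a test function in the equation for $u'$. Together with \eqref{energy} for $u'$, this gives the relative energy inequality
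\begin{equation}
\label{s1}
\|w(t)\|_2^2\leq\|w(0)\|_2^2+2\int_0^t\bigl(\langle\vartheta e_2,w\rangle-\langle w\cdot\nabla u,w\rangle\bigr)dr .
\end{equation}

\textit{Step 2.}~In It\^o's formula for $\mathcal E$, the martingale term vanishes by antisymmetry, and the It\^o correction cancels the contribution of $\kappa\Delta$. Thus $\dot{\mathcal E}=2\langle\mathsf j,\nabla\phi\rangle$. Since $\vartheta=\phi-\kappa\Delta\phi$ and $\dv u=0$, integration by parts gives $\langle u\vartheta,\nabla\phi\rangle=\kappa\langle\nabla\phi\cdot\nabla u,\nabla\phi\rangle$. Hence
\begin{equation}
\label{s2}
\dot{\mathcal E}\leq2\kappa\langle|\nabla u|,|\nabla\phi|^2\rangle+Cy .
\end{equation}

\textit{Step 3.}~We have $d\phi=(\phi-\vartheta-\Lambda\,\dv\mathsf j)dt-\sigma\nabla\phi\cdot dB_t$, and $w$ has no martingale part. Therefore
\begin{equation}
\label{s3}
d\langle w,\phi e_2\rangle=\bigl(-\langle\vartheta e_2,w\rangle+\mathcal R\bigr)dt-\sigma\sum_{l=1}^2\langle w,\partial_l\phi\,e_2\rangle dB^l_t,
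\end{equation}
where
$$
\mathcal R:=\langle S,\nabla P(\phi e_2)\rangle+\langle P(\vartheta e_2),\phi e_2\rangle+\langle w,(\phi-\Lambda\,\dv\mathsf j)e_2\rangle .
$$
We claim that $|\mathcal R|\leq Cy$. The first term is controlled by $\|S\|_2\leq C\|w\|_2$. The second lies between $0$ and $\mathcal E$, by Plancherel's theorem. For the third, write
$$
u\vartheta=u\phi-\kappa\sum_l\partial_l(u\,\partial_l\phi)+\kappa\sum_l\partial_lu\,\partial_l\phi .
$$
As $L^{4/3}\subset H^{-1}$, this yields
$$
\|\Lambda\,\dv\mathsf j\|_2\leq C\|\mathsf j\|_{H^{-1}}\leq C\bigl(\|u\|_\infty+\|\nabla u\|_4\bigr)\|\phi\|_{H^1}+C\|w\|_2\leq Cy^{1/2},
$$
and the claim follows.

\smallskip

\textit{Step 4.}~We add \eqref{s1}, twice \eqref{s3} and three times \eqref{s2}. The terms $\langle\vartheta e_2,w\rangle$ cancel. With $Z:=|w|^2+|\nabla\phi|^2$, we obtain
$$
y(t)\leq y(0)+C\int_0^t\bigl(y+\langle|\nabla u|,Z\rangle\bigr)dr+\mathcal M_t,
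$$
where $\mathcal M$ is a martingale with $d[\mathcal M]\leq Cy^2dt$. We have $\|Z\|_1\leq Cy$, and $\|Z\|_\infty\leq C$ because $\|\nabla\phi\|_\infty\leq C\|\vartheta\|_4$. So, by \eqref{cz}, for every $m\geq2$
$$
\langle|\nabla u|,Z\rangle\leq\|\nabla u\|_m\|Z\|_1^{1-1/m}\|Z\|_\infty^{1/m}\leq Cm\,y^{1-1/m}.
$$
The choice $m=\log(e^2+y^{-1})$ bounds this by $C\varrho(y)$, where $\varrho(y):=y\log(e^2+y^{-1})$. The function $\varrho$ is increasing and concave, and $\varrho(y)\geq y$.

Let $\bar y(t):=\E\sup_{r\leq t\wedge\tau_K}y(r)$, which is finite. By the BDG inequality,
$$
\E\sup_{r\leq t\wedge\tau_K}|\mathcal M_r|\leq C\,\E\Bigl(\int_0^{t\wedge\tau_K}y^2dr\Bigr)^{1/2}\leq\frac12\bar y(t)+C\int_0^t\bar y\,dr .
$$
Jensen's inequality now gives $\bar y(t)\leq2y(0)+C\int_0^t\varrho(\bar y)dr$. Since $\int_0^1dy/\varrho(y)=\infty$, Osgood's lemma completes the proof.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm_ex}]
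The data $\eta_{1/n}*u_0$, $\eta_{1/n}*\theta_0$ are smooth and belong to $\mathbf D_{s,M+1}$. Let $(u^n,\theta^n)$ be the corresponding solutions, which are global by Proposition \ref{prop_glob}. Let $\omega^n$ be their vorticities and $Y^n$ their flows \eqref{flow}.

\smallskip

\textit{Step 1.}~By \eqref{cons} and Propositions \ref{prop_lm} and \ref{prop_inf}, the suprema over $J_T$ of the norms of $u^n$, $\theta^n$ in $L^2\cap L^\infty$, and of $\|\omega^n\|_\infty$, are bounded in probability. The same is true for $\|\omega^n\|_2$. Indeed, in the plane $\omega^n(t)$ is supported in the disc of radius $M+1+2T\sup_{J_T}\|u^n\|_\infty+|\sigma|\sup_{J_T}|B|$. Hence, if Lemma \ref{lem_stab} is applied to the $n$-th and the $l$-th solutions, then $\mathbb P(\tau_K<T)\to0$ as $K\to\infty$, uniformly in $n$, $l$. The lemma thus shows that $(u^n,\theta^n)$ is a Cauchy sequence in probability in $C(J_T,L^2\times H^{-1})$, for every $T$.

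We pass to a subsequence that converges almost surely, locally uniformly in $t$. Its limit $(u,\theta)$ is adapted to the completed filtration of $B$. The $\theta^n$ are bounded in $L^2\cap L^\infty$ by a constant, and $u^n\to u$ strongly in $L^2$. Therefore we can pass to the limit in \eqref{cp}, tested against smooth functions, and in the energy equality.

\smallskip

\textit{Step 2.}~We shall use the following consequence of Fatou's lemma:
\begin{equation}
\label{fatou}
Z_n\text{ bounded in probability}\quad\Rightarrow\quad\liminf_nZ_n<\infty\ \text{ almost surely}.
\end{equation}
Fix $T$, $R$, $\gamma$ and take
$$
Z_n:=\sup_{t\in J_T}\bigl(\|\omega^n\|_2+\|\omega^n\|_\infty+\|u^n\|_{C^{1/2}}+\|\nabla Y^n_t\|_{C^\gamma(U_R)}\bigr).
$$
This sequence is bounded in probability by Step 1, \eqref{cz} and Proposition \ref{prop_glob}. Fix a realization, and a further subsequence along which $Z_n$ is bounded. By weak lower semicontinuity of the norms, $(u,\theta)$ is a weak solution and satisfies (\textit{i}).

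By \eqref{loglip}, $u$ is log-Lipschitz. So \eqref{flow} is uniquely solvable and defines measure preserving homeomorphisms $Y_t$. Interpolation between $L^2$ and $C^{1/2}$ shows that $u^n\to u$ uniformly, and then $Y^n\to Y$ uniformly by Osgood's lemma. Consequently, $\nabla Y_t$ is bounded in $C^\gamma(U_R)$ and $\det\nabla Y_t=1$. Finally, letting $n\to\infty$ in
$$
\langle\theta^n(t),\varphi\rangle=\langle\theta^n(0),\varphi\circ Y^n_t\rangle,\qquad\varphi\in C_c^\infty,
$$
we get $\theta(t)=\theta_0\circ Y_t^{-1}$. Countably many values of $T$, $R$, $\gamma$ suffice to obtain (\textit{ii}).
\end{proof}

\section{Proof of Theorem \ref{thm_reg}}

\begin{proof}[Proof of Theorem \ref{thm_reg}]
We use the approximations of the previous section. Mollification does not increase the $C^{k,\gamma}$ norms of the data. By \eqref{grad},
$$
\sup_{t\in J_T}\|\nabla\theta^n(t)\|_\infty\leq\|\nabla\theta_0\|_\infty\sup_{t\in J_T}\sup_{U_{M+1}}|\nabla Y^n_t| ,
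$$
and the right-hand side is bounded in probability by Proposition \ref{prop_glob}. By Lemma \ref{lem_bkm}, so is
$$
Z_n:=\sup_{t\in J_T}\bigl(\|u^n(t)\|_{C^{k,\gamma}}+\|\theta^n(t)\|_{C^{k,\gamma}}\bigr).
$$
H\"older norms are lower semicontinuous under convergence in the sense of distributions. Hence \eqref{fatou} gives \eqref{key}.
\end{proof}

\section{Proof of Theorem \ref{thm_un} (weak-strong uniqueness)}

\begin{proof}[Proof of Theorem \ref{thm_un}]
Let $(u',\theta')$ be an admissible weak solution with the same initial data. Then $\mathcal D(0)=0$, so by Lemma \ref{lem_stab} the two solutions coincide on $[0,\tau_K]$ almost surely. The process $\mathcal N$ is almost surely bounded on $J_T$, so $\tau_K=T$ for all sufficiently large $K$. As $T$ is arbitrary, the solutions are indistinguishable. The last assertion follows by taking for $(u,\theta)$ the solution of Theorem \ref{thm_ex}.
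\end{proof}

\end{document}
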